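\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\TW}{TW}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
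\title{Free energy fluctuations of multi-species SK models\\ at critical and low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limiting fluctuations of the free energy, at every temperature, for the spherical Sherrington--Kirkpatrick model with any fixed number of species and any irreducible matrix of interaction variances. No convexity is assumed, so deep Boltzmann machines are included. Throughout the low temperature phase, and for the ground state energy, the limit is the GOE Tracy--Widom law with explicit centering and scale. Near the critical temperature the results also hold for Ising spins. In a window of width $N^{-1/3}\sqrt{\log N}$ the limit is a sum of independent Gaussian and Tracy--Widom variables, and at the critical point the log-partition function has variance $\frac16\log N+O(1)$. Limit laws at or below the critical temperature were previously known for one-species and bipartite models, through the spectrum of a single classical random matrix. Our proof instead combines an interpolation between near-critical models with a Kac--Rice analysis of the ground state.
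\end{abstract}

\section{Introduction}
In the Sherrington--Kirkpatrick (SK) model and its spherical version (SSK), every pair of spins is coupled with the same variance. Multi-species models \cite{BCMT} drop this homogeneity. The spins are divided into $k$ groups, and the variance of a coupling depends on the two groups that it joins. The simplest example is the bipartite model, in which two groups interact only with each other. Another is the deep Boltzmann machine \cite{ABCM}, in which $k$ layers interact along a path. This paper concerns the fluctuations of the free energy for an arbitrary interaction pattern.

Fix $k\ge1$ and a nonzero symmetric $k\times k$ matrix $\Delta$ with nonnegative entries. We assume that $\Delta$ is irreducible, that is, the graph with edges $\{s,t\}$ for $\Delta_{st}>0$ is connected. Partition $\{1,\dots,N\}$ into species $I_1,\dots,I_k$ of sizes $N_s=\la_sN$. The ratios $\la_s$ may depend on $N$ but are bounded away from zero. Each species is either \emph{Ising}, with spins in $\{-1,1\}^{I_s}$, or \emph{spherical}, with spins in $\{x\in\bR^{I_s}:\|x\|^2=N_s\}$. Let $\Sigma$ be the product of these sets and $\omega$ the uniform probability measure on it. The Hamiltonian is
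\[
H(\sigma)=\tfrac12\sigma^TW\sigma,\qquad W_{ij}=W_{ji}\sim\cN\big(0,(1+\ind\{i=j\})\Delta_{st}/N\big)\quad\text{for }i\in I_s,\ j\in I_t,
\]
with independent entries up to symmetry. The partition function and the free energy at inverse temperature $\beta$ are
\[
Z_N(\beta)=\int_\Sigma e^{\beta H(\sigma)}\,\dd\omega(\sigma),\qquad F_N(\beta)=\frac1N\log Z_N(\beta).
\]
The deep Boltzmann machine corresponds to $\Delta_{st}=\ind\{|s-t|=1\}$, and the bipartite model is its case $k=2$.

\subsection{Background and related literature}
The limit of $F_N$ was found for positive semi-definite $\Delta$ in \cite{BCMT,Panchenko,BS22}, and recently for all $\Delta$ in \cite{CIM,CM}. Much less is known about fluctuations, which are surveyed in \cite{CWLsurvey}. At fixed high temperature they are Gaussian \cite{ALR,DW}.

For the SSK model, Baik and Lee \cite{BL16} proved Tracy--Widom fluctuations at low temperature. Landon \cite{Landon} and Johnstone, Klochkov, Onatski and Pavlyshyn \cite{JKOP} analyzed the critical window, where the limit is a sum of independent Gaussian and Tracy--Widom variables. For the bipartite spherical model, the low temperature result is due to Baik and Lee \cite{BL20}, and the critical window to Collins-Woodfin and Le \cite{CWL}, whose paper is our starting point. All of these proofs write $Z_N$ as a contour integral that depends only on the eigenvalues of one Wigner or Wishart matrix. For general $\Delta$, the partition function is not a function of the spectrum of $W$.

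For Ising spins, Dey and Kang \cite{DK} approached the critical point from the high temperature side. Du and Huang \cite{DH} then proved that, for the critical SK model, $\log Z_N$ has variance $\frac16\log N+O(1)$ and is asymptotically Gaussian. Y.~Chen \cite{YChen} gave a second proof of the variance estimate. Cheng, Liu, Shao and Xu \cite{CLSX} obtained the critical window for one species, and Tracy--Widom fluctuations up to $\beta-1\ll N^{-1/4}$. Du, Gong, Huang and Li \cite{DGHL} proved a critical central limit theorem for symmetric perceptrons, including the bipartite Ising model, and suggested that the scale $\frac16\log N$ is universal. The limit laws in \cite{DH,CLSX,DGHL} come from comparison with an exactly solvable spherical model built on the same disorder. Upper bounds on the critical variance for a class of multi-species Ising models are in \cite{CWLvar}. Beyond the one-species and bipartite cases, we know of no earlier limit law for these models at or below the critical temperature, for either type of spin.

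\subsection{Main theorems}
Give $\bR^k$ the inner product $(a,b)=\sum_s\la_sa_sb_s$, with norm $|a|$. Products and functions of vectors are taken coordinatewise, and $\one=(1,\dots,1)$. The operator
\begin{equation}\label{eq:S}
(Sa)_s=\sum_t\Delta_{st}\la_ta_t
\end{equation}
is self-adjoint. Let $\rho_1>\rho_2\ge\dots\ge\rho_k$ be its eigenvalues and $v$ the positive unit eigenvector for $\rho_1$. The critical inverse temperature and the \emph{effective size} of the model are
\begin{equation}\label{eq:Nstar}
\beta_c=\rho_1^{-1/2},\qquad N_*=N/\gamma^2,\quad\text{where }\gamma=(\one,v^3).
\end{equation}
We write $\TW_1$ for the GOE Tracy--Widom law. The inverse temperature may depend on $N$, and limits of random variables are in distribution.

\begin{theorem}\label{thm:low}
Suppose that all species are spherical, that $\beta$ is bounded, and that $\beta-\beta_c\gg N^{-1/3}\log N$. Let $q$ be the unique solution in $(0,1)^k$ of
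\begin{equation}\label{eq:q}
q_s=\beta^2(1-q_s)^2(Sq)_s,\qquad s=1,\dots,k,
\end{equation}
and set
\[
F(\beta)=\sum_s\la_s\Big(\frac{q_s}{1-q_s}+\frac12\log(1-q_s)\Big)+\frac{\beta^2}4\big(\one-q,S(\one-q)\big).
\]
Then
\[
2N\Big(\sum_sN_s\frac{q_s^3}{(1-q_s)^3}\Big)^{-1/3}\big(F_N(\beta)-F(\beta)\big)\to\TW_1.
\]
The ground state energy satisfies
\[
2\Big(\sum_sN_s(S\one)_s^{3/2}\Big)^{-1/3}\Big(\max_\Sigma H-\sum_sN_s(S\one)_s^{1/2}\Big)\to\TW_1.
\]
\end{theorem}

The next two theorems allow any combination of Ising and spherical species. They concern
\[
X_N=\log\frac{Z_N(\beta)}{\E Z_N(\beta)}=N\Big(F_N(\beta)-\frac{\beta^2}4(\one,S\one)\Big),\qquad \vt=N_*^{1/3}\Big(\frac{\beta^2}{\beta_c^2}-1\Big).
\]

\begin{theorem}\label{thm:crit}
Let each species be Ising or spherical.
\begin{enumerate}[(i)]
\item Suppose $\beta\le\beta_c$ and $\liminf\beta>0$. Then $(X_N+V/2)/\sqrt V\to\cN(0,1)$, where
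\[
V=-\frac12\sum_{j=1}^k\log\max\{1-\beta^2\rho_j,\,N^{-1/3}\}.
\]
\item Suppose $\beta=\beta_c(1+b_NN_*^{-1/3}\sqrt{\log N})$ with $b_N\to b\in\bR$. Then
\[
\frac{X_N+\frac1{12}\log N+\frac1{48}\vt_+^3}{\sqrt{\frac16\log N}}\to\cN(0,1)+\sqrt{\tfrac32}\,b_+\TW_1,
\]
where the two terms are independent and $x_+=\max\{x,0\}$.
\item Suppose $N^{-1/3}\sqrt{\log N}\ll\beta-\beta_c\ll N^{-2/9}$. Then
\[
\frac4\vt\Big(X_N+\frac1{12}\log N+\frac{\vt^3}{48}\Big)\to\TW_1.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:var}
There are constants $c_1,c_2$, independent of $k$, $\Delta$, the species sizes and the spin types, such that at $\beta=\beta_c$,
\[
\E X_N=-\tfrac12\ell+c_1+O(N^{-1/6}\log^2N),\qquad \Var X_N=\ell+c_2+O(N^{-1/6}\log^2N),
\]
where $\ell=\frac16\log N_*-\frac12\sum_{j\ge2}\log(1-\rho_j/\rho_1)$.
\end{theorem}

For spherical spins, the ranges in Theorems \ref{thm:low} and \ref{thm:crit} overlap and cover all temperatures. For Ising spins we make no claim at fixed $\beta>\beta_c$. Theorem \ref{thm:low} is not expected to extend there, since the fluctuations of $\log Z_N$ for one Ising species have order $N^{1/6}$ by \cite{OpenAI}.

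\begin{remark}
For the bipartite model with sizes $n,m$ and $n/m\to\la$, one finds $N_*=8(n^{-1/2}+m^{-1/2})^{-2}$. At $\beta=\beta_c+bn^{-1/3}\sqrt{\log n}$, the Tracy--Widom coefficient in Theorem \ref{thm:crit}(ii) becomes $\sqrt6\,\la^{1/4}(1+\la)^{-1/2}(1+\sqrt\la)^{-2/3}b_+$. This is the value derived in Section 4.3 of \cite{CWL}. The coefficient printed in Theorem 1.1 of that preprint has an extra factor $(1+\la)/\la$.
\end{remark}

\subsection{Overview of the proof methods}
The proof has two main steps. The first is a comparison principle, Lemma \ref{lem:compare}. Two near-critical models of comparable size and with the same $\vt$ have nearly the same law of $X_N$, up to an explicit Gaussian correction of order one. They may differ in the number of species, in $\Delta$ and in the type of spins. We join the models by a path of variance matrices along which $\vt$ is constant, and a cavity identity shows that the large terms in the derivative cancel. The errors are controlled by a bound of order $(\log N/N)^{1/3}$ on critical overlaps. We deduce this bound, without convexity, from an estimate of $\E Z_N^{3/2}$ and hypercontractivity.

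The second step, Lemma \ref{lem:reduce}, shows that $\log Z_N$ for a low temperature spherical model is an affine function of one ground state energy, up to $O(\log N)$. We use the Kac--Rice formula, and bound its determinant by a negative power of a critical partition function. The same ground state energy governs a family of models that reaches the critical point. There the comparison principle identifies its law with that of the top eigenvalue of a GOE matrix.

Iterating the comparison reduces $N$ to a power of $\log N$. Each halving of the size splits off an independent Gaussian of variance $\frac16\log2$. This explains both the coefficient $\frac16$ and the independence in Theorem \ref{thm:crit}(ii). Apart from a crude norm bound, the only random matrix input is the Tracy--Widom limit for the GOE.

Several ideas are borrowed. The cavity expansion follows Talagrand \cite{TalBook}, and was used near criticality in \cite{DK,DH}. The one-species fractional moment bound is an interpolation in the style of \cite{Guerra,Tal07}, combined with a decomposition by the planted overlap as in \cite{EK}. Gaussian convexity \cite{WKChen} was applied to the critical SK model in \cite{YChen}. Comparisons between one and several species at leading order appear in \cite{BS25,CIM}, and a flow that preserves the edge scaling was used for deformed Wigner matrices in \cite{LS}. For the Kac--Rice method in spherical spin glasses see \cite{ABC,HS}. The lower bound by a band around the ground state follows Subag \cite{Subag17,Subag23}.

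\subsection{Organization}
Section \ref{sec:prelim} collects the notation, the overlap bound and the cavity identity. Section \ref{sec:high} treats high temperature, and Section \ref{sec:compare} proves the comparison principle. Theorem \ref{thm:low} is proved in Section \ref{sec:low}, and Theorems \ref{thm:crit} and \ref{thm:var} in Section \ref{sec:window}. Two computations from Section \ref{sec:prelim} are carried out in Appendix \ref{sec:app}.

\section{Set-up and preliminaries}\label{sec:prelim}
\subsection{Preliminaries for multi-species models}
From now on we absorb $\beta^2$ into $\Delta$, except when returning to the statements of the theorems. A \emph{model} is a choice of species sizes, spin types and a symmetric matrix $\Delta$ with nonnegative entries, which need not be irreducible. We always assume $\la_s\ge\kappa$ and $\Delta_{st}\le1/\kappa$ for a fixed $\kappa\in(0,1)$. Constants $c,C$ and implied constants may depend on $\kappa$, and $N$ is large.

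The overlap of two configurations $\sigma^1,\sigma^2$ is the vector $R_{12}\in\bR^k$ with $(R_{12})_s=N_s^{-1}\sum_{i\in I_s}\sigma^1_i\sigma^2_i$. With $S$ as in \eqref{eq:S},
\begin{equation}\label{eq:cov}
\E H(\sigma^1)H(\sigma^2)=\frac N2(R_{12},SR_{12})\le\frac N2\rho_1|R_{12}|^2.
\end{equation}
Let $w_1,\dots,w_k$ be an orthonormal basis with $Sw_j=\rho_jw_j$, and put $T_j=(w_j,R_{12})$.

\begin{definition}
A model is \emph{regular} if $\rho_j\le1-\kappa$ for all $j\ge2$, and $\tau:=\rho_1-1$ is sufficiently small in absolute value, in terms of $\kappa$.
\end{definition}
In a regular model, $\rho_1$ is simple and we may take $w_1=v\ge0$ by the Perron--Frobenius theorem. We define $\gamma\in[1,C]$ and $N_*$ by \eqref{eq:Nstar}, and set
\[
\vt=N_*^{1/3}\tau,\qquad \ell=\frac16\log N_*-\frac12\sum_{j\ge2}\log(1-\rho_j)=\frac16\log N+O(1).
\]
By irreducibility and compactness, the models of Section 1 are regular when $\beta$ is close to $\beta_c$.

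\subsection{Probability preliminaries}
By a Gaussian field we mean a finite sum $H=\sum_\alpha\sqrt{c_\alpha}\,g_\alpha\phi_\alpha$, with independent standard Gaussians $g_\alpha$ and continuous functions $\phi_\alpha$ on $\Sigma$. Let $K$ be its covariance, $K_{ll'}=K(\sigma^l,\sigma^{l'})$, and let $\langle\cdot\rangle$ be the average over independent samples $\sigma^1,\sigma^2,\dots$ from its Gibbs measure. For $p\in\mathbb C$ we define
\[
L=\int e^{H(\sigma)-K(\sigma,\sigma)/2}\,\dd\omega(\sigma),\qquad \nu_p(f)=\E\big[L^p\langle f\rangle\big].
\]
For the Hamiltonian of a model, $\log L=X_N$.

Suppose that the $c_\alpha$ are $C^1$ functions of a parameter $u$, and denote $u$-derivatives by a dot. For a bounded function $f$ of $n\ge0$ replicas, Gaussian integration by parts gives
\begin{equation}\label{eq:interp}
\frac{\dd}{\dd u}\nu_p(f)=\nu_p\Big(f\Big[\sum_{l<l'\le n}\dot K_{ll'}+(p-n)\sum_{l\le n}\dot K_{l,n+1}+\frac{(p-n)(p-n-1)}2\dot K_{n+1,n+2}\Big]\Big).
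\end{equation}
The diagonal terms are cancelled by the normalization of $L$. In particular,
\begin{equation}\label{eq:interp0}
\frac{\dd}{\dd u}\E L^p=\frac{p(p-1)}2\,\nu_p(\dot K_{12}).
\end{equation}
These formulas hold with any nonzero finite measure in place of $\omega$. We also use the following results.
\begin{itemize}
\item \emph{Kahane's inequality} \cite{Kahane}. A pointwise increase of $K$ increases $\E L^p$ if $p>1$, and decreases it if $0<p<1$. This follows from \eqref{eq:interp0}.
\item \emph{Gaussian convexity} \cite[Theorem 1]{WKChen}. Let $X$ be a convex function of a standard Gaussian vector, with all exponential moments finite. Then $p\mapsto p^{-1}\log\E e^{pX}$, extended by continuity at $0$, is convex on $\bR$.
\item \emph{Hypercontractivity} \cite{Nelson}. The Ornstein--Uhlenbeck operator $U$ with correlation $2^{-1/2}$ satisfies $\|UY\|_2\le\|Y\|_{3/2}$.
\item \emph{Quadratic forms} \cite[Lemma 1]{LM}. For a standard Gaussian vector $g$, a matrix $Q\succeq0$ and $y>0$, we have $|g^TQg-\tr Q|\le2\|Q\|_{\rm HS}\sqrt y+2\|Q\|y$ with probability at least $1-2e^{-y}$.
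\item \emph{Tracy--Widom limit} \cite{TW}. If $k=1$ and $\Delta=1$, the top eigenvalue $\mu_1$ of $W$ satisfies $N^{2/3}(\mu_1-2)\to\TW_1$.
\end{itemize}

\subsection{Bounds on moments and overlaps}
\begin{lemma}\label{lem:apriori}
Let $(\log N/N)^{1/3}\le\delta\le1$. Suppose that a Gaussian field on $\Sigma$ satisfies $K_{12}\le\frac N2(1+\delta)|R_{12}|^2+O(1)$. Then:
\begin{enumerate}[(i)]
\item $\E L^{3/2}\le e^{CN\delta^3}$;
\item $\E L^{-x}\le e^{Cx(x+1)N\delta^3}$ for all $x>0$;
\item if $\delta\le1/3$, then $\nu_0(|R_{12}|^j)\le C_j\delta^j$ for every $j\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is proved in Appendix \ref{sec:app1}.

For (ii), note that $\log L$ is a convex function of $(g_\alpha)$. Hence $\Phi(p)=p^{-1}\log\E L^p$ is convex. Since $\Phi(1)=0$, we get $-\Phi(-x)\le2(x+1)\Phi(3/2)$, and (ii) follows from (i).

For (iii), let $H'$ be an independent Gaussian field with covariance $N\delta|R_{12}|^2$, and put $Y=\langle e^{H'(\sigma)-N\delta/2}\rangle$. The normalized partition function of $H+H'$ is $LY$. Part (i), with $3\delta$ in place of $\delta$, gives $\E(LY)^{3/2}\le e^{CN\delta^3}$. Now condition on $H$ and apply hypercontractivity in the variables defining $H'$. Since $UY=\langle e^{H'/\sqrt2-N\delta/4}\rangle$,
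\[
Q:=\big\langle e^{N\delta|R_{12}|^2/2}\big\rangle=\|UY\|_2^2\le\|Y\|_{3/2}^2 .
\]
Therefore $\E[L^{3/2}Q^{3/4}]\le e^{CN\delta^3}$. By Cauchy--Schwarz and (ii), $\E Q^{3/8}\le e^{CN\delta^3}$. A Gibbs probability is at most its own $3/8$ power, so Markov's inequality gives
\[
\nu_0(\ind\{|R_{12}|>x\delta\})\le\E\big(Qe^{-x^2N\delta^3/2}\big)^{3/8}\le e^{(C-3x^2/16)N\delta^3}.
\]
Integrating this tail proves (iii).
\end{proof}

We call $p\in\mathbb C$ \emph{admissible} if $|p|=O(1)$ and $|\re p|=O((N\delta^3)^{-1})$. Later constants may depend on these two implied constants. For such $p$ we have $\E|L^p|^4\le C$, by Jensen's inequality if $\re p\ge0$ and by (ii) otherwise. Thus
\begin{equation}\label{eq:holder}
|\nu_p(f_1f_2)|\le C\,\nu_0(|f_1|^2)^{1/2}\,\nu_0(|f_2|^4)^{1/4}.
\end{equation}
In particular, $\nu_p$ of a product of $j$ overlap coordinates is $O(\delta^j)$.

\subsection{The cavity identity}
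The next lemma, proved in Appendix \ref{sec:app2}, shows that Ising and spherical species obey the same equation to the order that we need.

\begin{lemma}\label{lem:cavity}
Consider a model with $\rho_1\le1+\delta$, where $(\log N/N)^{1/3}\le\delta\le1/3$. Let $p$ be admissible and $f=(a,R_{12})$ with $|a|=O(1)$. Then, for each species $s$,
\begin{equation}\label{eq:cavity}
\nu_p\big(f\,(R_{12}-SR_{12})_s\big)=\frac{a_s}N\nu_p(1)+(p-2)\,\nu_p\big(f\,(SR_{13})_s\,\widetilde R_s\big)+O(\delta^4),
\end{equation}
where $\widetilde R_s=(SR_{23})_s$ if $s$ is Ising and $\widetilde R_s=(R_{23})_s$ if $s$ is spherical.
\end{lemma}
Take $a=w_j$, multiply by $\la_s(w_j)_s$ and sum over $s$. With \eqref{eq:holder}, this gives
\begin{equation}\label{eq:Tj}
(1-\rho_j)\,\nu_p(T_j^2)=N^{-1}\nu_p(1)+O\big(\delta^2\nu_0(T_j^2)^{1/2}+\delta^4\big).
\end{equation}

\section{High temperature}\label{sec:high}
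Away from the critical window, \eqref{eq:Tj} already determines the law of $L$.

\begin{lemma}\label{lem:high}
Suppose $1-\rho_1\ge N^{-1/3}\log^3N$, and let $V=-\frac12\log\det(I-S)$. Then $\E L^p=e^{p(p-1)V/2}+o(1)$, uniformly for bounded imaginary $p$.
\end{lemma}
\begin{proof}
Consider the models $uS$ for $0\le u\le1$. Put $\delta=(\log N/N)^{1/3}$ and $d_j=1-u\rho_j\in(0,2]$. From \eqref{eq:Tj} with $p=0$ we get $\nu_0(T_j^2)\le C\delta^3/d_j$. Substituting this back into \eqref{eq:Tj},
\[
N\nu_p(T_j^2)=d_j^{-1}\nu_p(1)+O\big(N\delta^{7/2}d_j^{-3/2}\big).
\]
Let $V_u=-\frac12\log\det(I-uS)=\frac12\sum_{n\ge1}u^n\tr(S^n)/n$, which increases with $u$. Since $\dot K_{12}=\frac N2\sum_j\rho_jT_j^2$, formula \eqref{eq:interp0} becomes
\[
\frac{\dd}{\dd u}\E L^p=\frac{p(p-1)}2\dot V_u\,\E L^p+O\Big(N\delta^{7/2}\sum_j|\rho_j|d_j^{-3/2}\Big).
\]
The integral of the error over $[0,1]$ is $O(N\delta^{7/2}(1-\rho_1)^{-1/2})=O(\log^{-1/3}N)$. As $\re(p(p-1))\le0$, solving the equation does not amplify this error.
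\end{proof}

\section{Comparison of models near the critical temperature}\label{sec:compare}
In this section all models are regular, and
\[
\delta=\max\{|\tau|,(\log N/N)^{1/3}\},\qquad \e=N^{1/2}\delta^2+N\delta^4 .
\]

\subsection{Reduction to one overlap}
Write $R_{ll'}=r_{ll'}v+R^\perp_{ll'}$, where $r_{ll'}=(v,R_{ll'})$. The component $R^\perp$ is much smaller than $\delta$. As a result, the cubic terms in \eqref{eq:cavity} are all essentially multiples of the single quantity
\[
\Theta=N(p-2)\,\nu_p(r_{12}r_{13}r_{23}).
\]

\begin{lemma}\label{lem:master}
We have $\nu_0(|R_{12}^\perp|^2)\le C(N^{-1}+\delta^4)$. Moreover, for admissible $p$ and bounded $a,w\in\bR^k$,
\begin{equation}\label{eq:master}
N\nu_p\big((a,R_{12})\,(w,R_{12}-SR_{12})\big)=(a,w)\,\nu_p(1)+(a,v)(w,v^2)\,\Theta+O(\e).
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:Tj} with $p=0$, because $1-\rho_j\ge\kappa$ for $j\ge2$.

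In the cubic term of \eqref{eq:cavity}, replace each $R_{ll'}$ by $r_{ll'}v$. By \eqref{eq:holder}, the error is $O(\delta^2(N^{-1/2}+\delta^2))=O(\e/N)$. Replacing $Sv=(1+\tau)v$ by $v$ costs a further $O(\delta^4)$. The cubic term thus equals $N^{-1}\big((a,v)v_s^2\Theta+O(\e)\big)$. Multiplying \eqref{eq:cavity} by $N\la_sw_s$ and summing over $s$ gives \eqref{eq:master}.
\end{proof}

\subsection{The comparison principle}
\begin{lemma}\label{lem:compare}
Consider two regular models of sizes $N$ and $N'\in[N/2,2N]$, and mark the quantities of the second with a prime. The numbers of species and the spin types are arbitrary. If $\vt=\vt'$, then for admissible $p$,
\[
\E (L')^p=e^{p(p-1)(\ell'-\ell)/2}\,\E L^p+O(|p|\e).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: a path between the models.} Regard both models as defined on the disjoint union of their species, with $\widetilde N=N+N'$ spins, by giving variance zero to all new couplings. This pads the matrix of $S$ with zeros and multiplies $v$ and $\gamma$ by $(\widetilde N/N)^{1/2}$. Hence $L$, $\tau$, $N_*$ and $\ell$ are unchanged. The same holds for the second model. We now write $N$ for $\widetilde N$. The vectors $v$ and $v'$ have disjoint supports.

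Let $v\otimes v$ denote the operator $a\mapsto(v,a)v$, which corresponds to $\Delta_{st}=v_sv_t$. We join $S$ to $S'$ in three stages.
\begin{enumerate}[(a)]
\item Move linearly from $S$ to $(1+\tau)\,v\otimes v$.
\item Follow $(1+\tau_u)\,v_u\otimes v_u$ for $0\le u\le\pi/2$, where
\[
v_u=v\cos u+v'\sin u,\qquad \tau_u=\vt N^{-1/3}(\one,v_u^3)^{2/3}.
\]
\item Move linearly from $(1+\tau')\,v'\otimes v'$ to $S'$.
\end{enumerate}
All variances stay nonnegative, and all models on the path are regular after decreasing $\kappa$. Along the path $\vt$ is constant, $\dot S$ and $\dot v$ are bounded, $\ell$ varies by $O(1)$, and $\delta$ and $\e$ vary by bounded factors.

\emph{Step 2: the derivative.} In this step all symbols refer to the current point of the path, and we omit the replica indices $12$. Differentiating $Sv=(1+\tau)v$, $|v|=1$ and $\gamma=(\one,v^3)$ gives
\[
\dot Sv=\dot\tau v+(1+\tau-S)\dot v,\qquad(\dot v,v)=0,\qquad(\dot v,v^2)=\dot\gamma/3 .
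\]
Consequently,
\begin{equation}\label{eq:split}
(R,\dot SR)=\dot\tau r^2+2r(\dot v,R-SR)+2\tau r(\dot v,R^\perp)+(R^\perp,\dot SR^\perp).
\end{equation}
We apply $N\nu_p$ to each term. The third contributes $O(\e)$, by \eqref{eq:holder} and Lemma \ref{lem:master}.

For the first two terms, use \eqref{eq:master} with $a=v$, first for $w=\dot v$ and then for $w=v$:
\[
2N\nu_p\big(r(\dot v,R-SR)\big)=\tfrac23\dot\gamma\,\Theta+O(\e),\qquad
-N\tau\,\nu_p(r^2)=\nu_p(1)+\gamma\Theta+O(\e).
\]
Eliminating $\Theta$, we find that these two terms contribute
\[
N\Big(\dot\tau-\frac{2\dot\gamma}{3\gamma}\tau\Big)\nu_p(r^2)-\frac{2\dot\gamma}{3\gamma}\nu_p(1)+O(\e).
\]
The coefficient of $\nu_p(r^2)$ is zero, because $\vt=N^{1/3}\gamma^{-2/3}\tau$ is constant.

For $i,j\ge2$, \eqref{eq:master} gives $N\nu_p(T_iT_j)=\ind\{i=j\}(1-\rho_j)^{-1}\nu_p(1)+O(\e)$. The last term of \eqref{eq:split} therefore contributes
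\[
\nu_p(1)\sum_{j\ge2}\frac{(w_j,\dot Sw_j)}{1-\rho_j}+O(\e)=-\nu_p(1)\frac{\dd}{\dd u}\sum_{j\ge2}\log(1-\rho_j)+O(\e).
\]
To see the equality, note that the $w_j$ can be taken constant in stages (a) and (c), and that both sums vanish in stage (b).

Adding up, $N\nu_p((R,\dot SR))=2\dot\ell\,\nu_p(1)+O(\e)$. By \eqref{eq:cov} and \eqref{eq:interp0},
\[
\frac{\dd}{\dd u}\E L^p=\frac{p(p-1)}2\,\dot\ell\;\E L^p+O(|p|\e).
\]
Integrating along the path proves the lemma.
\end{proof}

\section{Low temperature}\label{sec:low}
In this section all species are spherical. We fix a regular model that is exactly critical, so that $Sv=v$, and assume $v_s\ge\kappa$ for all $s$. We reach the low temperature phase by enlarging the spheres.

Let $P_s$ be the coordinate projection of $\bR^N$ onto $I_s$, and write $x_s=P_sx$. We identify a vector $z\in\bR^k$ with the matrix $\sum_sz_sP_s$. For $\xi\in(0,\infty)^k$, let
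\[
\Sigma(\xi)=\{x\in\bR^N:\|x_s\|^2=N_s\xi_s\text{ for all }s\},\qquad Z(\xi)=\Av_{\Sigma(\xi)}e^{H},
\]
where $\Av$ denotes the uniform average. Define
\[
\Gamma=\max_{\Sigma(v)}H-N(\one,v),\qquad \cF(\theta)=\theta(\one,v)-\tfrac12\big(\one,\log(\one+\theta v)\big)+\tfrac14(\one,S\one).
\]
The next two subsections prove the following lemma.

\begin{lemma}\label{lem:reduce}
Fix $\theta_0>0$. With probability $1-O(N^{-1})$, for all $\theta\in[0,\theta_0]$,
\[
\log Z(\one+\theta v)=N\cF(\theta)+\theta\,\Gamma+O(\log N).
\]
\end{lemma}
We fix $C_0$ such that $\bP(\|W\|>C_0)\le e^{-N}$, which is possible by the usual net argument. We will use one deterministic inequality twice.

\begin{lemma}\label{lem:det}
Let $n_s\in\{N_s-1,N_s\}$ and $1\le\xi_s\le C$. Let $Q\succeq0$ be a matrix on $\bigoplus_s\bR^{n_s}$ with $\|Q\|\le C$. Then
\[
\det Q\le N^{O(1)}\prod_s(e\xi_s)^{-n_s}\,\Big(\Av_{\{\|x_s\|^2=n_s\xi_s\ \forall s\}}e^{-x^TQx/2}\Big)^{-2}.
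\]
\end{lemma}
\begin{proof}
We may assume $\det Q>0$. Then $\int e^{-x^TQx/2}\dd x=(\det Q)^{-1/2}\prod_s(2\pi)^{n_s/2}$. Restrict the integral to the set where $\|x_s\|/\sqrt{n_s\xi_s}\in[1,1+N^{-1}]$ for all $s$. By Stirling's formula this set has volume $N^{O(1)}\prod_s(2\pi e\xi_s)^{n_s/2}$. Projecting its points radially onto the product of spheres changes $x^TQx$ by $O(1)$.
\end{proof}

\subsection{Kac--Rice analysis of the ground state}
Let $x\in\Sigma(v)$. The tangent space $\mathcal T$ at $x$ is the orthogonal complement of $x_1,\dots,x_k$. Let $P$ be the projection onto $\mathcal T$, and define
\[
E_{st}=x_s^TWx_t,\qquad B_t=PWx_t,\qquad W^\circ=PWP|_{\mathcal T},\qquad z_s=\frac1{N_sv_s}\sum_tE_{st},\qquad M=z|_{\mathcal T}-W^\circ .
\]
Then $H(x)=\frac N2(z,v)$. On the manifold $\Sigma(v)$, the gradient of $H$ at $x$ is $\sum_tB_t$ and the Hessian is $-M$.

The law of $W$ is invariant under rotations within each species. For fixed $x$ we may therefore take each $x_s$ along a coordinate axis, and read off the following facts.
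\begin{itemize}
\item The families $(E_{st})$ and $(B_t)$ and the matrix $W^\circ$ are independent.
\item The $E_{st}$ with $s\le t$ are independent centered Gaussians with variances $(1+\ind\{s=t\})N\Delta_{st}\la_s\la_tv_sv_t$.
\item The vectors $P_sB_t$ are independent isotropic Gaussians in $P_s\mathcal T$, with variance $\pi_{st}:=\Delta_{st}\la_tv_t$ in each coordinate. Note that $\sum_t\pi_{st}=v_s$.
\item $W^\circ$ is a matrix with the same entry variances as $W$, and with species sizes $N_s-1$.
\end{itemize}
Let $Z^\circ$ and $L^\circ$ be the partition function of the spherical model with matrix $W^\circ$ and its normalized version. Then
\begin{equation}\label{eq:Zcirc}
Z^\circ=L^\circ e^{N(\one,S\one)/4+O(1)},\qquad \E(L^\circ)^{-4}\le N^C .
\end{equation}
The second bound is Lemma \ref{lem:apriori}(ii), since removing spins does not increase $\rho_1$. Put
\[
D=\exp\big(N[(\one,z)-1-\tfrac12(\one,S\one)]\big),\qquad \cB=\{M\succeq0,\ \|W\|\le C_0\}.
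\]
Lemma \ref{lem:det} with $\xi=\one$ shows that on $\cB$,
\begin{equation}\label{eq:detM}
\det(M+h)\le N^C\,D\,e^{N(\one,h)}\,(L^\circ)^{-2}\qquad\text{for all }h\in[0,1]^k.
\end{equation}

Since $N(\one,z)=\sum_{s,t}E_{st}/v_s$, we have
\begin{equation}\label{eq:Emean}
\bar E_{st}:=\Cov\big(E_{st},N(\one,z)\big)=N\Delta_{st}\la_s\la_t(v_s+v_t),\qquad \Var\big(N(\one,z)\big)=N\big[1+(\one,S\one)\big].
\end{equation}
Hence $\E D=e^{-N/2}$. For fixed $x$, let $\widetilde\bP$ be the law of $W$ conditioned on $\sum_tB_t=0$ and reweighted by $D/\E D$. Under $\widetilde\bP$, the objects $(E_{st})$, $(B_t)$ and $W^\circ$ are still independent, and $W^\circ$ keeps its law. Each $E_{st}$ is Gaussian with mean $\bar E_{st}$ and variance $O(N)$.

\begin{lemma}\label{lem:KR}
There is a constant $C_1$ with the following property. Let $\cA$ be a Borel set of pairs $(x,W)$ that is invariant under rotations within species. Then
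\[
\bP\big(\|W\|\le C_0\text{ and }(x,W)\in\cA\text{ for some maximizer }x\text{ of }H\text{ on }\Sigma(v)\big)
\]
is bounded both by $N^{C_1}\widetilde\E[D^{-1}\det M\,\ind_{\cA\cap\cB}]$ and by $N^{C_1}\widetilde\bP(\cA)^{1/2}$.
\end{lemma}
\begin{proof}
The gradient at $x$ is a nondegenerate Gaussian vector, whose density at zero is $\prod_s(2\pi v_s)^{-(N_s-1)/2}$. A maximizer is a critical point with $M\succeq0$. By the weighted Kac--Rice formula \cite[Theorem 6.4 and Proposition 6.5]{AW} and rotation invariance, the expected number of critical points $x$ with $(x,W)\in\cA\cap\cB$ is
\[
\mathrm{Vol}(\Sigma(v))\prod_s(2\pi v_s)^{-(N_s-1)/2}\;\E\Big[\det M\,\ind_{\cA\cap\cB}\,\Big|\,\sum_tB_t=0\Big].
\]
The cited formula is stated for bounded continuous weights. It extends to indicators because both sides define finite measures in $(x,W)$.

By Stirling's formula, the factor in front of the expectation is $N^{O(1)}e^{N/2}=N^{O(1)}/\E D$. This gives the first bound. The second follows from \eqref{eq:detM} with $h=0$, Cauchy--Schwarz and \eqref{eq:Zcirc}.
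\end{proof}

At a maximizer, $z-W$ is nonnegative on $\mathcal T$. We need it to be almost nonnegative on all of $\bR^N$.

\begin{lemma}\label{lem:psd}
There is a constant $\Lambda$ such that the following holds with $\eta=\Lambda N^{-1}\log N$. With probability $1-O(N^{-1})$, we have $\|W\|\le C_0$, and every maximizer of $H$ on $\Sigma(v)$ satisfies
\[
L^\circ\ge N^{-C},\qquad z+\eta-W\succ0,\qquad\det(z+\eta-W)\ge N^{-C}D .
\]
\end{lemma}
\begin{proof}
Until $\Lambda\ge1$ is chosen at the end, no constant depends on it.

\emph{Step 1: traces.} With probability $1-O(N^{-1})$, we have $\|W\|\le C_0$ and every maximizer satisfies
\begin{equation}\label{eq:good}
\det M\ge N^{-C}D,\qquad L^\circ\ge N^{-C},\qquad|E_{st}-\bar E_{st}|\le N^{3/4}\quad\text{for all }s,t.
\end{equation}
The first inequality comes from the first bound in Lemma \ref{lem:KR}. The other two come from the second bound, together with \eqref{eq:Zcirc} and Gaussian tails.

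By \eqref{eq:detM} and \eqref{eq:good}, $\det(M+\eta P_s)\le N^Ce^{N_s\eta}\det M$. Let $G=(M+\eta)^{-1}$, so that $G\preceq(M+\eta P_s)^{-1}$. Concavity of $\log\det$ gives
\[
\eta\tr(P_sG)\le\eta\tr\big(P_s(M+\eta P_s)^{-1}\big)\le\log\frac{\det(M+\eta P_s)}{\det M}\le N_s\eta+C\log N.
\]
Thus
\begin{equation}\label{eq:trace}
\tr(P_sG)\le N_s+CN/\Lambda .
\end{equation}
In particular, $\tr G\le2N$ if $\Lambda$ is large.

\emph{Step 2: quadratic forms.} For $a\in\bR^k$, let $|a|_0$ be its distance to $\bR\one$, and put
\[
B(a)=\sum_ta_tB_t,\qquad\bar a_s=\frac1{v_s}\sum_t\pi_{st}a_t,\qquad\varsigma_s(a)=\sum_t\pi_{st}(a_t-\bar a_s)^2\le C|a|_0^2.
\]
Under $\widetilde\bP$, the vector $B(a)$ is a centered Gaussian in $\mathcal T$ with covariance $\sum_s\varsigma_s(a)P_s$, and it is independent of $M$. If $M\succeq0$ and $\tr G\le2N$, then $\|G\|\le1/\eta$ and $\|G\|_{\rm HS}^2\le2N/\eta$. Apply the bound on quadratic forms with $y=(2C_1+2)\log N$. For fixed $a$, the $\widetilde\bP$-probability that these two conditions hold while
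\begin{equation}\label{eq:quad}
\Big|B(a)^TGB(a)-\sum_s\varsigma_s(a)\tr(P_sG)\Big|\le CN\Lambda^{-1/2}|a|_0^2
\end{equation}
fails is at most $2N^{-2C_1-2}$. Since $B(\one)=0$, the expression inside the absolute value is a quadratic form on $\bR^k/\bR\one$. By polarization it suffices to control finitely many $a$. Lemma \ref{lem:KR} now shows that, with probability $1-O(N^{-1})$, \eqref{eq:quad} holds for all $a$ at every maximizer.

\emph{Step 3: the Schur complement.} The block of $z+\eta-W$ on $\mathcal T$ is $M+\eta\succ0$. Its Schur complement is a quadratic form on the vectors $x(a)=\sum_ta_tx_t$. By the definition of $z$, its value at $x(a)$ is
\begin{equation}\label{eq:schur}
\eta\|x(a)\|^2+\frac12\sum_{s,t}(a_s-a_t)^2E_{st}-B(a)^TGB(a).
\end{equation}
By \eqref{eq:Emean},
\[
\frac12\sum_{s,t}(a_s-a_t)^2\bar E_{st}=\sum_sN_s\sum_t\pi_{st}(a_t-a_s)^2=\sum_sN_s\big[\varsigma_s(a)+v_s(a_s-\bar a_s)^2\big].
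\]
Using \eqref{eq:good}, \eqref{eq:trace} and \eqref{eq:quad}, we find that \eqref{eq:schur} is at least
\[
\eta\|x(a)\|^2+N\big(v,(a-\bar a)^2\big)-CN\big(\Lambda^{-1/2}+N^{-1/4}\big)|a|_0^2 .
\]
Now $v(a-\bar a)=(I-S)(av)$. By the spectral gap, the norm of this vector is at least $\kappa\,\mathrm{dist}(av,\bR v)\ge c|a|_0$. So for $\Lambda$ large, \eqref{eq:schur} is at least $\eta\|x(a)\|^2$. It follows that $z+\eta-W\succ0$, and that its determinant is at least $\eta^k\det M\ge N^{-C}D$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:reduce}}
We work on the event of Lemma \ref{lem:psd}. Fix a maximizer $x$ and put $\xi=\one+\theta v$. We must show that
\begin{equation}\label{eq:goal}
\log Z(\xi)=\theta H(x)-\tfrac N2(\one,\log\xi)+\tfrac N4(\one,S\one)+O(\log N).
\end{equation}

\emph{Upper bound.} Let $Q=z+\eta-W$. For $\sigma\in\Sigma(\xi)$ we have $H(\sigma)=\frac N2(z+\eta\one,\xi)-\frac12\sigma^TQ\sigma$. Lemmas \ref{lem:det} and \ref{lem:psd} give
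\[
\log Z(\xi)\le\tfrac N2(z,\xi)-\tfrac N2-\tfrac N2(\one,\log\xi)-\tfrac12\log D+C\log N.
\]
Substituting the definition of $D$ and using $\frac N2(z,\xi-\one)=\theta H(x)$ yields the upper bound in \eqref{eq:goal}.

\emph{Lower bound.} Write a uniform point of $\Sigma(\xi)$ as $\sigma=\sum_s\alpha_sx_s/\|x_s\|+y$ with $y\in\mathcal T$. The $\alpha_s$ are independent, with densities $N^{O(1)}(1-\alpha^2/(N_s\xi_s))^{(N_s-3)/2}$. Hence the event
\[
0\le\alpha_s-\sqrt{N_s\theta v_s}\le N^{-1}\quad\text{for all }s
\]
has probability at least $N^{-C}e^{-N(\one,\log\xi)/2}$. On this event, the first component of $\sigma$ has energy $\theta H(x)+O(1)$.

Given the $\alpha_s$, the vector $y$ is uniform on a product of spheres in $\mathcal T$ with squared radii $N_s+O(1)$. The cross term in $H(\sigma)$ is odd in $y$, so dropping it decreases the average of $e^{H(\sigma)}$. Rescaling the squared radii to $N_s-1$ changes $H(y)$ by $O(1)$. Therefore
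\[
Z(\xi)\ge N^{-C}e^{-N(\one,\log\xi)/2}\,e^{\theta H(x)}\,Z^\circ .
\]
The lower bound in \eqref{eq:goal} follows from \eqref{eq:Zcirc} and $L^\circ\ge N^{-C}$. \qed

\subsection{Low temperature free energy}
We identify the law of $\Gamma$ by taking $\theta$ small.

\begin{lemma}\label{lem:TW}
The variable $\chi=2(\gamma N)^{-1/3}\,\Gamma$ converges to $\TW_1$.
\end{lemma}
\begin{proof}
If $k=1$, then $\chi=N^{2/3}(\mu_1-2)$ and the claim is the Tracy--Widom limit for the GOE.

In general, for $\xi=\one+\theta v$, the quantity $Z(\xi)$ is the partition function of the spherical model with variances $\xi_s\Delta_{st}\xi_t$. We mark the quantities of this model with a subscript $\theta$. It is regular for small $\theta$, after decreasing $\kappa$. First order perturbation theory gives $\tau_\theta=2\gamma\theta+O(\theta^2)$ and $v_\theta=v+O(\theta)$, so
\[
\vt_\theta=2\theta(\gamma N)^{1/3}(1+O(\theta)).
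\]
Since $Sv=v$, we have $\log\E Z(\xi)=\frac N4(\xi,S\xi)=\frac N4[(\one,S\one)+2\theta(\one,v)+\theta^2]$. Expanding the logarithm in $\cF$ gives
\[
N\cF(\theta)-\log\E Z(\xi)=-\tfrac16N\gamma\theta^3+O(N\theta^4).
\]
By Lemma \ref{lem:reduce}, with probability $1-O(N^{-1})$,
\begin{equation}\label{eq:near}
\log L_\theta=-\frac{\vt_\theta^3}{48}+\frac{\vt_\theta}4(1+O(\theta))\,\chi+O\big(\log N+\vt_\theta^4N^{-1/3}\big).
\end{equation}

Take $\theta=N^{-3/10}$. Then $\vt_\theta$ has order $N^{1/30}$, and the last error in \eqref{eq:near} is $o(\vt_\theta)$. Let $L'$ belong to the one-species spherical model with $N$ spins and the same value $\vt_\theta$. By \eqref{eq:near} for $k=1$,
\[
\frac4{\vt_\theta}\Big(\log L'+\frac{\vt_\theta^3}{48}\Big)\to\TW_1 .
\]
Apply Lemma \ref{lem:compare} with $p=4\ii y/\vt_\theta$ for fixed real $y$. Here $p\to0$, $\e\to0$ and $\ell'-\ell_\theta=O(1)$, so $\E L_\theta^p-\E(L')^p\to0$. By L\'evy's continuity theorem the last display also holds for $L_\theta$, and \eqref{eq:near} gives $\chi\to\TW_1$.
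\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
We return to the notation of Section 1, and first solve \eqref{eq:q}. Let $g:[0,\infty)\to[0,1)$ be the inverse of $x\mapsto x/(1-x)^2$. It is increasing and strictly concave, with $g(0)=0$ and $g'(0)=1$. Equation \eqref{eq:q} reads $q=\Psi(q)$, where $\Psi(q)=g(\beta^2Sq)$. Since $\beta^2\rho_1>1$, we have $\Psi(cv)\ge cv$ for small $c>0$. The iterates of $\Psi$ starting from $cv$ increase to a positive fixed point. If $q,q'$ were positive fixed points with $c=\min_sq_s/q_s'<1$, then $q\ge\Psi(cq')>cq'$ in every coordinate, which is impossible. This proves uniqueness.

Let $m=\one-q$. Its coordinates are bounded below, by \eqref{eq:q}. Consider the model with variances $\widehat\Delta_{st}=\beta^2m_s\Delta_{st}m_t$. By \eqref{eq:q},
\[
\widehat S(q/m)=\beta^2m\,Sq=q/m .
\]
This model is therefore critical, and $q/m=\theta\hat v$ with $\theta=|q/m|=O(1)$. The matrices $\widehat\Delta$ lie in a compact set of irreducible matrices, so the assumptions of this section hold for some $\kappa$.

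The substitution $x=m^{-1/2}\sigma$ maps $\Sigma$ onto $\Sigma(\one/m)=\Sigma(\one+\theta\hat v)$, and turns $\beta H$ into the Hamiltonian of the new model. Hence $Z_N(\beta)=\widehat Z(\one+\theta\hat v)$. Moreover,
\[
\widehat\cF(\theta)=F(\beta),\qquad \theta^3\hat\gamma N=\sum_sN_s\frac{q_s^3}{(1-q_s)^3}.
\]
Finally, $\beta^2\rho_1\le(1+C\theta)^2$, so $\theta\ge c(\beta-\beta_c)$ and $\theta N^{1/3}\gg\log N$. The first claim now follows from Lemmas \ref{lem:reduce} and \ref{lem:TW}.

For the ground state, take instead $m=(S\one)^{-1/2}$ and $\widehat\Delta_{st}=m_s\Delta_{st}m_t$. Then $\widehat S(\one/m)=\one/m$, so the model is critical and $\one/m=\theta\hat v$ for some $\theta>0$. The same substitution gives $\max_\Sigma H=N(\one,\one/m)+\theta\widehat\Gamma$, and $\theta^3\hat\gamma N=\sum_sN_s(S\one)_s^{3/2}$. Lemma \ref{lem:TW} completes the proof.
\end{proof}

\section{The critical window and independence of the two limits}\label{sec:window}
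For a given $\vt$, let $L_{(n)}$ be the normalized partition function of the one-species spherical model with $n$ spins and $\tau=\vt n^{-1/3}$. For this model $\ell=\frac16\log n$.

\subsection{Proof of Theorem \ref{thm:crit}}
By passing to subsequences, it suffices to consider three cases.

\emph{Case 1: $\vt\le-\log^3N$.} Only part (i) is concerned, and Lemma \ref{lem:high} applies. The series for $V$ in its proof has nonnegative terms, so $V\ge\frac14\tr S^2\ge c$. The claim follows by taking $p=\ii y/\sqrt V$.

\emph{Case 2: $|\vt|\le\log^3N$.} Let $n=\lceil\log^{45}N\rceil$ and $n_j=2^jn$ for $0\le j\le J$, where $N/2<n_J\le N$. Since $|\vt|\le n^{1/15}$, the model of size $n_j$ has $\delta\le n_j^{-4/15}$ and $\e\le2n_j^{-1/30}$.

Apply Lemma \ref{lem:compare} to consecutive members of the list $L_{(n_0)},\dots,L_{(n_J)},L$, with $p=\ii y$ and $y\in[-1,1]$. The exponential factor has modulus at most one in each doubling step, and is bounded in the last step. The errors therefore add up to $O(n^{-1/30})$. Uniformly in $y\in[-1,1]$,
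\begin{equation}\label{eq:factor}
\E e^{\ii yX_N}=e^{-(y^2+\ii y)V'/2}\;\E e^{\ii y\log L_{(n)}}+o(1),\qquad V'=\ell-\tfrac16\log n=\tfrac16\log N+O(\log\log N).
\end{equation}
The main term is the characteristic function of $\log L_{(n)}$ plus an independent $\cN(-V'/2,V')$ variable.

Write $O_\bP(a_N)$ for a random variable whose ratio to $a_N$ is tight. We claim that
\begin{equation}\label{eq:small}
\log L_{(n)}=-\frac{\vt_+^3}{48}+\frac{\vt_+}4\chi_n+O_\bP(\log\log N),\qquad\text{where }\chi_n\to\TW_1.
\end{equation}
For $\vt>0$ this is \eqref{eq:near} with $k=1$ and $n$ spins, since $\vt^4n^{-1/3}$ and $\vt^2n^{-1/3}$ tend to zero. For $\vt\le0$ it follows from Markov's inequality, because $\E L_{(n)}=1$ and $\E L_{(n)}^{-1}\le n^C$ by Lemma \ref{lem:apriori}(ii).

In each part of the theorem, the normalizing factor is at least of order $\sqrt{\log N}$, so errors of order $\log\log N$ are negligible. In part (i) we have $V=\frac16\log N+O(\log\log N)$. In part (ii), $\vt/\sqrt{\log N}\to2b$. In part (iii), $\vt\gg\sqrt{\log N}$. All three statements now follow from \eqref{eq:factor}, \eqref{eq:small} and L\'evy's continuity theorem.

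\emph{Case 3: $\log^3N\le\vt\ll N^{1/9}$.} Only part (iii) is concerned. We have $\log N+\vt^4N^{-1/3}=o(\vt)$, so \eqref{eq:near} with $k=1$ proves the statement for $\log L_{(N)}$. Also $\e\le C(1+\vt^4N^{-1/3})=o(\vt)$. Lemma \ref{lem:compare} with $p=4\ii y/\vt$ therefore gives $\E L^p-\E L_{(N)}^p\to0$, which transfers the statement to $X_N$. \qed

\subsection{Proof of Theorem \ref{thm:var}}
Consider two models as in Lemma \ref{lem:compare} with $\vt=0$, so that $\e=O(N^{-1/6}\log^{2/3}N)$. The entire function
\[
h(p)=\E(L')^p-e^{p(p-1)(\ell'-\ell)/2}\,\E L^p
\]
is $O(|p|\e)$ on the disc $|p|\le1/\log N$. By Cauchy's estimates, $h'(0)=O(\e)$ and $h''(0)=O(\e\log N)$. Jensen's inequality and Lemma \ref{lem:apriori}(ii) give $\E\log L=O(\log N)$. It follows that each of the quantities
\[
\E\log L+\tfrac12\ell\qquad\text{and}\qquad\Var(\log L)-\ell
\]
differs between the two models by $O(N^{-1/6}\log^2N)$.

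Along the sequence $L_{(2^j)}$ these differences are summable. The two quantities thus converge to limits $c_1$ and $c_2$, with error $O(2^{-j/6}j^2)$. To finish, compare a general critical model with $L_{(2^j)}$, where $N/2<2^j\le N$. \qed

\appendix
\section{Appendix: Section 2 proofs}\label{sec:app}
\subsection{Proof of Lemma \ref{lem:apriori}(i)}\label{sec:app1}
Put $\beta^2=1+\delta$. The kernel $\frac N2\beta^2|R_{12}|^2=\sum_s\frac{N_s}2\beta^2(R_{12})_s^2$ is the covariance of $k$ independent one-species models. Adding a bounded constant to a covariance multiplies $\E L^{3/2}$ by a bounded factor. By Kahane's inequality, and since $N\delta^3\ge\log N$, it suffices to prove that
\begin{equation}\label{eq:onespecies}
\E L^{3/2}\le(n+1)e^{Cn\delta^3}
\end{equation}
for one species with $n$ spins and covariance $\frac n2\beta^2R_{12}^2$. As in \cite{DH}, the spherical partition function is the average of the Ising one over Haar rotations of $W$. By Jensen's inequality, we only need to treat Ising spins.

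For $m\in\{-1,-1+\frac2n,\dots,1\}$, let $L_m$ be the contribution to $L$ from the configurations with $\sum_i\sigma_i=nm$. Write $L^{3/2}=L\cdot L^{1/2}$ and use the first factor to shift the Gaussian field. By the sign symmetry of the model,
\begin{equation}\label{eq:planted}
\E L^{3/2}=\E\Big(\sum_me^{n\beta^2m^2/2}L_m\Big)^{1/2}\le\sum_me^{n\beta^2m^2/4}\,\E L_m^{1/2}.
\end{equation}
Since $L_m=L_{-m}$, we may take $m\ge0$. Let $y=\beta^2m\in[0,2]$. We have
\[
\tfrac n2\beta^2R_{12}^2+\tfrac n2\beta^2m^2\ge nyR_{12}.
\]
The left side is the covariance of $H$ plus an independent constant Gaussian field. The right side is the covariance of $\sqrt y\sum_ig_i\sigma_i$. Apply Kahane's inequality with $p=\frac12$, and then bound the indicator of $\{\sum_i\sigma_i=nm\}$ by $e^{y(\sum_i\sigma_i-nm)}$. This gives
\[
e^{-n\beta^2m^2/16}\,\E L_m^{1/2}\le e^{-nym/2}\Big(\E\big[e^{-y/2}\cosh(\sqrt yg+y)\big]^{1/2}\Big)^n=e^{-nym/2+n\psi(y)},
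\]
where $\psi(y)=\log\E[e^{-y/2}\cosh(\sqrt yg)]^{3/2}$. The last equality is a Gaussian shift. The $m$-th term of \eqref{eq:planted} is therefore at most
\begin{equation}\label{eq:term}
\exp\Big(n\Big[\psi(y)-\frac{3y^2}{16\beta^2}\Big]\Big).
\end{equation}

By \eqref{eq:interp0} for a single spin, $\psi'=\frac38h_{3/2}$, where
\[
h_a(y)=\frac{\E[\cosh^a(\sqrt yg)\tanh^2(\sqrt yg)]}{\E\cosh^a(\sqrt yg)} .
\]
Both $\log\cosh$ and $\tanh^2$ increase with $|g|$, so $h_a$ increases with $a$. Hence $h_{3/2}(y)\le h_2(y)=\tanh y<y$ for $y>0$. Near zero, Taylor expansion gives $h_a(y)=y-(2-a)y^2+O(y^3)$. By compactness, $h_{3/2}(y)\le y-cy^2$ on $[0,2]$. The bracket in \eqref{eq:term} is thus at most $\frac3{16}\delta y^2-\frac c8y^3\le C\delta^3$. This proves \eqref{eq:onespecies}. \qed

\subsection{Proof of Lemma \ref{lem:cavity}}\label{sec:app2}
We repeatedly use \eqref{eq:holder}, Lemma \ref{lem:apriori}(iii) and the inequality $\delta/N\le\delta^4$.

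\emph{Spherical species.} Write $x_{ll'}=(R_{ll'})_s$ and $y_{ll'}=(SR_{ll'})_s$. Let $\partial$ denote differentiation in $\sigma^1$ along the vector field $\sigma^2_s-x_{12}\sigma^1_s$, which is tangent to the sphere of species $s$. The divergence of this field on the sphere is $-(N_s-1)x_{12}$. Integration by parts on the sphere gives
\[
(N_s-1)\langle fx_{12}\rangle=\langle\partial f\rangle+\langle f\,\partial H(\sigma^1)\rangle,\qquad \partial f=\la_sa_s(1-x_{12}^2).
\]
By \eqref{eq:cov}, $\Cov(\partial H(\sigma^1),H(\sigma^l))=N_sy_{1l}(x_{2l}-x_{12}x_{1l})$, which vanishes for $l=1$. Multiply the last display by $L^p/N_s$, take expectations and integrate by parts in the disorder:
\[
\Big(1-\frac1{N_s}\Big)\nu_p(fx_{12})=\frac{a_s}N\nu_p(1-x_{12}^2)+\nu_p\big(fy_{12}(1-x_{12}^2)\big)+(p-2)\,\nu_p\big(fy_{13}(x_{23}-x_{12}x_{13})\big).
\]
The terms that do not appear in \eqref{eq:cavity} are $O(\delta^4+\delta^2/N)$.

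\emph{Ising species.} Fix $i\in I_s$ and put $\zeta_l=\sigma_i^l$. Let $R^-_{ll'}$ be the overlap with the term of site $i$ removed, and set $f^-=(a,R_{12}^-)$ and $y_{ll'}=(SR^-_{ll'})_s$. Then $f=f^-+a_s\zeta_1\zeta_2/N$. By symmetry among the sites of $I_s$,
\begin{equation}\label{eq:sym}
\nu_p\big(f\,(R_{12})_s\big)=\nu_p(f\zeta_1\zeta_2)=\frac{a_s}N\nu_p(1)+\nu_p(f^-\zeta_1\zeta_2).
\end{equation}
Multiply the variances of the entries $W_{ij}$, $j\ne i$, by $u\in[0,1]$, and write $\nu_{p,u}$ for the resulting average. Then $\dot K_{ll'}=\zeta_l\zeta_{l'}y_{ll'}$. The covariance changes by $O(1)$, so Lemma \ref{lem:apriori} applies for every $u$. By \eqref{eq:interp}, each $u$-derivative brings down one factor $\zeta_l\zeta_{l'}y_{ll'}$ with $l\neq l'$, and so gains a factor $O(\delta)$.

At $u=0$, the $\zeta_l$ are uniform signs, independent of each other and of everything else. Only terms in which each $\zeta_l$ has an even power survive. For $\varphi(u)=\nu_{p,u}(f^-\zeta_1\zeta_2)$, formula \eqref{eq:interp} thus gives
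\[
\varphi(0)=0,\qquad\varphi'(0)=\nu_{p,0}(f^-y_{12}),\qquad\varphi''(0)=2(p-2)\,\nu_{p,0}(f^-y_{13}y_{23}),\qquad\sup_u|\varphi'''(u)|=O(\delta^4).
\]
If $g$ does not involve the $\zeta_l$, the first derivative of $\nu_{p,u}(g)$ vanishes at $u=0$. Hence $\nu_{p,0}$ may be replaced by $\nu_p$ in $\varphi'(0)$ and $\varphi''(0)$, with error $O(\delta^4)$. Replacing $R^-$ by $R$ then costs $O(\delta/N)$. Taylor's formula for $\varphi(1)$, inserted in \eqref{eq:sym}, gives \eqref{eq:cavity}. \qed

\end{document}
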